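\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.8in]{geometry}
\numberwithin{equation}{section}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}[assumption]{Definition}
\newtheorem{lemma}[assumption]{Lemma}
\newtheorem{proposition}[assumption]{Proposition}
\newtheorem{theorem}[assumption]{Theorem}
\newtheorem{corollary}[assumption]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\dd}{\mathrm d}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\pf}{\noindent\textbf{Proof:} }

\begin{document}
\title{Exponentially convergent numerical methods for SDEs without globally monotone coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
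We show that SDEs with analytic coefficients can be sampled to accuracy $\varepsilon$ with a number of operations polynomial in $\log(1/\varepsilon)$. The same polynomial bound covers the dimension, the time horizon and the size of the coefficients on the region visited by the solution. The error is measured under a coupling with the exact solution. We assume no monotonicity, commutativity, ellipticity or H\"ormander condition. In particular, for polynomial coefficients, exponential integrability of the exact solution is enough for convergence faster than any order. The method is a stopped splitting scheme corrected by rejection sampling. Its analysis rests on a continuity estimate for the logarithm of the Malliavin determinant whose constants depend on neither the dimension nor the degree.
\end{abstract}

\section{Introduction}

Many stochastic differential equations (SDEs) in applications have a drift $f$ or a diffusion $g$ of superlinear growth. The Euler--Maruyama method then diverges \cite{HJK11}. Taming repairs this \cite{HJK12}, and the classical rates are well understood under the global monotonicity condition
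\begin{equation}\label{mono}
\langle x-y,f(x)-f(y)\rangle+\tfrac q2\|g(x)-g(y)\|^2\le K|x-y|^2 .
\end{equation}
The Lorenz equation and the van der Pol oscillator are among the models that violate \eqref{mono}. For such equations Hutzenthaler and Jentzen \cite{HJ20} proved strong order $\frac12$, using the exponential moments of the scheme in \cite{HJW}. Dai and Wang \cite{DW} raised the order to $1$ and $\frac32$. These results need a Lyapunov function that gives exponential integrability and also dominates the local monotonicity constant. The higher order schemes need iterated integrals as well, which are hard to generate.

Behind this line of work is the question of how fast a nonlinear SDE can be simulated. For polynomial ordinary differential equations the answer is known: the cost is polynomial in the number of digits and the length of the trajectory \cite{PG}. Nothing similar holds for SDEs if the method must follow a given Brownian path from its point values. Order $\frac12$ is then a barrier \cite{CC}, and without \eqref{mono} convergence can be arbitrarily slow \cite{JMY}. In a simulation, however, no path is given in advance, and it suffices that the output can be coupled closely with the solution.

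In this sense Davie \cite{Da} obtained every fixed order when $g$ has full rank, and Flint and Lyons \cite{FL} obtained orders between $\frac12$ and $1$ for degenerate noise. Cubature \cite{LV} has high weak order, with constants that grow with the order and the horizon. Exact simulation goes back to Beskos and Roberts \cite{BR}. The multivariate algorithm of \cite{BZ} has infinite expected cost. Blanchet, Jin and Liu \cite{BJL} recently achieved finite expected cost for bounded, uniformly elliptic coefficients. Chen, Chewi, Rakhlin and Zhang \cite{CCRZ} reach cost polylogarithmic in $1/\varepsilon$, with explicit dependence on the dimension, for Langevin diffusions. They use Girsanov's theorem and name general SDEs as a direction for further work.

In this article we treat general SDEs with analytic coefficients. Suppose $f$ and $g$ are bounded by $L$ on a complex neighbourhood of a ball of radius about $R$, and are computed by a program of length $s_0$. Theorem~\ref{main} gives an algorithm that uses at most
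\[
\big(d+m+s_0+L+T+\log(1/\varepsilon)\big)^C
\]
operations and whose output $Y$ can be coupled with the solution so that
\[
\PP(|X_T-Y|>\varepsilon)\le\varepsilon+\PP\big(\sup\nolimits_{t\le T}|X_t|>R\big).
\]
Here $d$ and $m$ are the dimensions of the state and the noise, and $C$ is an absolute constant. The noise may be degenerate in any way, and the cost contains no Gronwall factor $e^{LT}$. For polynomial coefficients, the Lyapunov condition of \cite{DW} alone gives error $\exp(-(\text{cost})^{c})$ (Corollary~\ref{cor}). To our knowledge, no polylogarithmic bound was previously available for general degenerate SDEs, even in fixed dimension and under \eqref{mono}. For classes of merely smooth coefficients, even the computation of expectations can be arbitrarily hard \cite{MY}.

There are two main difficulties. First, a Taylor expansion to this accuracy has exponentially many iterated integrals. We never sample them. We propose from a first order splitting scheme and remove its bias by rejection, with a weight obtained by integration by parts. Second, the Malliavin matrix can have exponentially different eigenvalues, and it degenerates on events that cannot be ignored at accuracy $\varepsilon$. We detect the degeneration in advance, stop, and restart. Theorem~\ref{key} is what shows that this happens rarely.

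Several ideas are borrowed. Rejection with randomized weights is as in \cite{BR,CCRZ}, and the use of Malliavin weights for discretization errors follows \cite{BT}. The reduction to triangular systems is a stochastic Taylor expansion \cite{BA}. Lemma~\ref{kane} is a form of Kane's anticoncentration lemma \cite{Ka}, and the proof of Theorem~\ref{key} is in the spirit of Gehring's lemma \cite{Ge}.

Section 2 collects notation and polynomial inequalities. Section 3 constructs the method, and Section 4 studies the Malliavin matrix. The convergence theorem is proved in Section 5 and applied in Section 6.

\section{Preliminaries and notations}

Let $W$ be an $m$-dimensional Brownian motion and consider, up to its explosion time,
\begin{equation}\label{sde}
\dd X_t=f(X_t)\dd t+g(X_t)\dd W_t,\qquad X_0=x_0\in\R^d .
\end{equation}
Norms are Euclidean or Hilbert--Schmidt, and $\mathbb B_R$ is the closed real ball of radius $R$. We work in the real number model. Unit cost is charged for an arithmetic operation, a comparison, a square root, a value of $\exp,\log,\sin,\cos$, and a uniform or standard normal draw.

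\begin{assumption}\label{ass}
There are $R,L\ge1$ with $x_0\in\mathbb B_R$ such that $f,g$ extend holomorphically to a neighbourhood of $\{z\in\mathbb C^d:\operatorname{dist}(z,\mathbb B_{R+2})\le1\}$ and satisfy $|f|,\|g\|\le L$ there. On $\mathbb B_{R+2}$ they are computed by a straight-line program of $s_0$ instructions, each an arithmetic operation or one of $\exp,\log,\sin,\cos$.
\end{assumption}

We write $C,c$ for positive constants and $\poly(n)$ for a quantity bounded by $n^C$. The distance $d_{\rm BL}$ between two laws is the supremum of the difference of the integrals of a $1$-Lipschitz function bounded by $1$. The Prokhorov distance is at most $d_{\rm BL}^{1/2}$. So, by Strassen's theorem, $d_{\rm BL}<\varepsilon^2$ gives a coupling at distance at most $\varepsilon$ with probability at least $1-\varepsilon$.

\subsection{Polynomial inequalities}

A \emph{Gaussian polynomial} of degree at most $B$ is a Hilbert space valued element of the Wiener chaoses of order at most $B$ of a standard Gaussian element $\omega$. Here $\omega$ may be a finite vector or include a Brownian motion. We write $\nabla$ and $\delta$ for the Malliavin derivative and its adjoint \cite{Nu}. We use the following facts.

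\smallskip\noindent\textbf{(P1)} A Hilbert space valued polynomial of degree at most $B$ on $[-r,r]$ satisfies Markov's inequality $\sup|p'|\le B^2r^{-1}\sup|p|$. Hence, if it is bounded by $1$ at $4B^2+1$ equally spaced points of $[-r,r]$, its $l$-th coefficient is bounded by $2(B^2/r)^l$.

\smallskip\noindent\textbf{(P2)} If a Gaussian polynomial of degree at most $l$, $l\ge1$, satisfies $\PP(|F|\le a)\ge\frac12$, then $\|F\|_p\le(Clp)^la$ for $p\ge2$. This is the Carbery--Wright inequality \cite[Theorem 8]{CW} applied to $|F|^2$.

\smallskip\noindent\textbf{(P3)} Let $q\ge1$ be a polynomial on $\R$. Write $q(\lambda)=a\prod|\lambda-z_j|^2$ with $z_j=x_j-iy_j$ and $y_j>0$. Then $u(z)=\log a+2\sum\log|z-z_j|$ is the Poisson extension of $\log q$. It is nonnegative and harmonic in the upper half-plane, and increasing in $\operatorname{Im}z$. With the Cauchy law $\pi_\rho(\dd\lambda)=\rho\,\dd\lambda/(\pi(\rho^2+\lambda^2))$ we have $u(i\rho)=\int\log q\,\dd\pi_\rho$. This function is convex in $\log\rho$, since
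\[
\rho\,\partial_\rho u(i\rho)=2\sum_j\frac{\rho}{\rho+y_j}\cdot\frac{(\rho+y_j)^2}{x_j^2+(\rho+y_j)^2}
\]
is increasing.

\smallskip
For independent standard Gaussian elements $y,\xi$ and $z\in\R$, put
\[
\omega(z)=\frac{(1-z^2)y+2z\xi}{1+z^2}=y\cos\phi+\xi\sin\phi,\qquad z=\tan(\phi/2).
\]
This element is again standard. If $F$ has degree at most $B$, the addition formula for Hermite polynomials shows that $F(\omega(z))$ is a trigonometric polynomial in $\phi$, and that
\begin{equation}\label{coef}
(1+z^2)^BF(\omega(z))=\sum_{l=0}^{2B}z^lF^{[l]}(y,\xi),
\end{equation}
where $F^{[0]}=F(y)$ and $F^{[l]}$ has degree at most $l$ in $\xi$.

\begin{lemma}\label{kane}
Let $F$ have degree at most $B$ and let $0<\eta<1$. With probability at least $1-\eta$, we have $\frac12|F(y)|\le|F(\omega(z))|\le2|F(y)|$ for all $|z|\le c\eta/B^2$.
\end{lemma}
\pf Assume $F\ne0$. The trigonometric polynomial $\phi\mapsto|F(y\cos\phi+\xi\sin\phi)|^2$ has at most $4B$ complex zeros modulo $2\pi$, and its law is invariant under real shifts. So it has a zero within distance $\varrho=c\eta/B$ of the origin with probability at most $\eta$. If it has none, its logarithmic derivative is bounded by $CB/\varrho$ on $|\phi|\le\varrho/2$. \qed

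\begin{lemma}\label{div}
If $U$ is a polynomial vector field, $\delta U$ has degree at most $B$, and $q\in\mathbb N$, then $\|\delta U\|_{2q}\le2\sqrt{qB}\,\|U\|_{2q}$.
\end{lemma}
\pf Put $F=\delta U$. The chaos expansion gives $\|\nabla F^q\|_2\le\sqrt{qB}\|F^q\|_2$. Hence
\[
\E F^{2q}=\tfrac{2q-1}{q}\E\big[F^{q-1}\langle\nabla F^q,U\rangle\big]\le2\sqrt{qB}\,\|F\|_{2q}^{2q-1}\|U\|_{2q}.\qquad\qed
\]

\subsection{Triangular systems}

\begin{definition}
A \emph{triangular system of size $n$} consists of a point $x\in\R^d$ and polynomial vector fields $V_0,\dots,V_m$ with the following properties. We have $d,m\le n$ and $|x|\le2^n$. The fields are computed by at most $n$ additions and multiplications, and the absolute values of their coefficients sum to at most $2^n$. There are $\gamma_1,\dots,\gamma_d\in\{1,\dots,n\}$ such that, when $x^a$ is given degree $\gamma_a$, each component $V_i^a$ has degree less than $\gamma_a$.
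\end{definition}

Such a system defines the Stratonovich equation $\dd X=\sum_{i=0}^mV_i(X)\circ\dd W^i$, where $W^0_t=t$. Let $P_t$ be its semigroup and $K_t$ the inverse Jacobian of its flow. For a multi-index $w=a_1\cdots a_l$ with entries in $\{0,\dots,m\}$, let $\|w\|$ be $l$ plus the number of zeros. Let $S_w$ be the corresponding iterated Stratonovich integral and $\ad_w=\ad_{V_{a_1}}\cdots\ad_{V_{a_l}}$. For $1\le i\le m$ put $b_{w,i}(t)=K_t(\ad_wV_i)(X_t)$. Then
\begin{equation}\label{jets}
\dd b_{w,i}=\sum_{a=0}^m b_{aw,i}\circ\dd W^a .
\end{equation}
Each $V_i$ lowers the degree, so brackets of more than $n$ fields vanish and all stochastic Taylor expansions terminate. Thus $X_t$, $K_t$ and $b_{w,i}(t)$ are polynomials in $X_0$ and the iterated integrals, of degree $\poly(n)$ and with coefficients bounded by $2^{\poly(n)}$. The same holds, together with \eqref{jets}, for a polygonal driving path. The flow of a linear combination of the $V_i$ is computed exactly by $n$ Picard iterations.

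\section{A new family of stopped splitting methods with rejection}

Fix a triangular system of size $n$ and an integer $\nu\ge n^{C_0}$, where $C_0$ is a large absolute constant. The method has parameters $r\in(0,1)$ and powers of two $J\le M$. Throughout, $J$, $M$ and $1/r$ are bounded by fixed powers of $\nu$, and $n$ is large depending on these powers. This is no loss, since a system of size $n$ also has every larger size.

Divide $[0,1)$ into the $\nu$ \emph{blocks} $[0,2^{1-\nu})$ and $[2^{l-1-\nu},2^{l-\nu})$, $2\le l\le\nu$. Divide each block into $J$ equal \emph{windows} and into $M$ equal steps. This gives a mesh $0=t_0<\dots<t_{\nu M}=1$ with $h_k=t_{k+1}-t_k$. Let $\lfloor t\rfloor$ be the left endpoint of the window containing $t$.

We consider two models. Both start from $X_0=x+2^{-n}\omega_0$ with $\omega_0$ standard normal.
\begin{itemize}
\item[(E)] $X$ is the exact solution, and $\omega=(\omega_0,W)$.
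\item[(S)] $X_{t_{k+1}}=\exp(h_kV_0)\circ\exp(\sqrt{h_k}\sum_{i\ge1}\zeta_k^iV_i)(X_{t_k})$, where the $\zeta_k^i$ are independent standard normal, and $\omega=(\omega_0,\zeta)$.
\end{itemize}
Model (S) is the flow along a polygonal path. Its one-step transition operator is denoted by $Q_k$.

In both models $\nabla X_t=K_t^{-1}A_t$, and we put $\Gamma_t=A_tA_t^*\ge4^{-n}I$. In (E),
\begin{equation}\label{gram}
\Gamma_t=4^{-n}I+\sum_{i=1}^m\int_0^tb_{\emptyset,i}b_{\emptyset,i}^*\,\dd s .
\end{equation}
In (S), the column of $A_t$ belonging to $\zeta_k^i$, $t_k<t$, is $\sqrt{h_k}$ times the mean of $KV_i(X)$ along the $k$-th noise segment. In both models $A_tA_s^*=\Gamma_s$ for $s\le t$.

\subsection{Integration by parts and the stopping test}

A \emph{letter} is a pair $a=(i,j)$ with $1\le i\le m$ and $0\le j<n$. Its weight is $|a|=2j+1$. A \emph{word} $\alpha$ is a finite sequence of letters, and $|\alpha|$ is its total weight. There are at most $(2m)^\ell$ words of weight $\ell$. With $s=\lfloor t_k\rfloor$, define
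\[
V_{k,a}=\frac{h_k^{j+1/2}}{j!}\ad_{V_0}^jV_i,\qquad D_k=\det\Gamma_s,\qquad
N_{k,a}=A_s^*\adj(\Gamma_s)K_{t_k}V_{k,a}(X_{t_k}).
\]
Both $D_k$ and $N_{k,a}$ are Gaussian polynomials of degree at most some $B=\poly(n)$. The derivative of $X_{t_k}$ in the direction $N_{k,a}/D_k$ is $V_{k,a}(X_{t_k})$.

We take $\omega=\omega(z_*)$ for a small $z_*>0$, condition on $y$, and differentiate in $\xi$ only. Put
\[
U_{k,a}=\frac{1+z_*^2}{2z_*}\,\frac{N_{k,a}}{D_k},\qquad\delta_{k,a}F=\delta(FU_{k,a}).
\]
For $\alpha=a_1\cdots a_l$ let $V_{k,\alpha}=V_{k,a_1}\cdots V_{k,a_l}$ and $\delta_{k,\alpha}=\delta_{k,a_l}\cdots\delta_{k,a_1}$. Then
\begin{equation}\label{ibp}
\E_\xi\big[F\,(V_{k,\alpha}\varphi)(X_{t_k})\big]=\E_\xi\big[(\delta_{k,\alpha}F)\,\varphi(X_{t_k})\big].
\end{equation}
Here and below, $F$ is a polynomial divided by a product of determinants $D_j$, and $\varphi$ is smooth with derivatives of polynomial growth. Since $D_j$ is bounded below, there is no difficulty with integrability.

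In the notation \eqref{coef}, a direction $\xi$ \emph{passes at step $k$} if $D_k(y)\le2^\nu$ and
\begin{equation}\label{test}
|D_k^{[l]}(y,\xi)|\le D_k(y)r^{-l},\qquad|N_{k,a}^{[l]}(y,\xi)|\le D_k(y)(r\sqrt M)^{-|a|}r^{-l}\qquad\text{for all }l,a.
\end{equation}
We call $y$ \emph{regular at step $k$} if a random direction passes with probability at least $\frac12$. This depends only on $y$ up to time $t_k$.

\begin{lemma}\label{weights}
There are $z_*>0$ and $\Theta\ge1$, independent of $M$, with $1/z_*,\Theta\le\poly(\nu/r)$, such that the following holds in both models. If $l\le2\nu$ and $y$ is regular at the steps $k_1,\dots,k_l$, then
\[
\|\delta_{k_l,a_l}\cdots\delta_{k_1,a_1}1\|_{L^{2\nu}(\xi)}\le\Theta^l(r\sqrt M)^{-\sum|a_i|}.
\]
\end{lemma}
\pf Let $p=200\nu^4$ and $z_*=cr/(B\nu^2p)$. At a regular step, (P2) applies to each coefficient in \eqref{test}. Summing \eqref{coef} gives
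\[
\|D_k/D_k(y)-1\|_{2\nu p}\le\frac1{100\nu},\qquad\|N_{k,a}/D_k(y)\|_{2\nu p}\le2(r\sqrt M)^{-|a|}.
\]
Let $D=\prod_{i\le l}D_{k_i}/D_{k_i}(y)$. By H\"older's inequality, $\|D-1\|_p\le\frac18$, and $U_{k_i,a_i}=N_i/D$ for polynomials $N_i$ with $\|N_i\|_p\le4z_*^{-1}(r\sqrt M)^{-|a_i|}$.

Using $\langle\nabla D,U\rangle=D\delta U-\delta(DU)$, we find that the first $i$ operators applied to $1$ give $F_i/D^{2i}$, where $F_0=1$ and
\[
F_{i+1}=(2i+2)D\,\delta(F_iN_{i+1})-(2i+1)\,\delta(DF_iN_{i+1}).
\]
These polynomials have degree $\poly(\nu)$. Put $q_i=12\nu-4i$ and note that $p\ge q_0^2$. Lemma~\ref{div} and H\"older's inequality give
\[
\|F_{i+1}\|_{q_{i+1}}\le\poly(\nu)\|N_{i+1}\|_p\|F_i\|_{q_i}.
\]
Finally, $D\ge4^{-\nu l}$ everywhere and $\PP(D<\frac12)\le4^{-p}$. Hence $\|D^{-2l}\|_{4\nu}\le4^l+1$. Since $q_l\ge4\nu$, the claim follows. \qed

\smallskip
Put $\kappa=\Theta/(r\sqrt M)$. A product of weight $\ell$ as in the lemma has norm at most $\kappa^\ell$. We always take $M$ so large that
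\begin{equation}\label{small}
\vartheta:=m(\nu M)^{1/4}\kappa\le10^{-3}.
\end{equation}
This holds once $M$ exceeds a suitable power of $\nu/r$.

\subsection{The correction weight}

Write $P_{h_k}=\widetilde P_ke^{h_kV_0}$ and $Q_k=\widetilde Q_ke^{h_kV_0}$, where $e^{hV_0}\varphi=\varphi\circ\exp(hV_0)$. Then $\widetilde P_k$ is the transition operator on $s\in[0,1]$ of the generator
\[
\mathcal L_s=\tfrac12\sum_i\Big(\sum_js^jV_{k,(i,j)}\Big)^2 .
\]
Define $p_\emptyset=1$, and $p_{\alpha ab}=p_\alpha/|\alpha ab|$ if the letters $a,b$ have the same first index. All other $p_\alpha$ are zero. Define $q_\alpha=\E[\zeta^{i_1}\cdots\zeta^{i_l}]/l!$ for $\alpha=(i_1,0)\cdots(i_l,0)$, and $q_\alpha=0$ otherwise. All these numbers lie in $[0,1]$, and $p_\alpha=q_\alpha$ for $|\alpha|\le3$.

\begin{lemma}\label{expand}
If $|\varphi|\le1$ and $\ell\ge0$, then
\[
\Big|\E_\xi\big[F\,\widetilde P_k\varphi(X_{t_k})\big]-\sum_{|\alpha|\le\ell}p_\alpha\E_\xi\big[(\delta_{k,\alpha}F)\varphi(X_{t_k})\big]\Big|\le\sum_{\ell<|\alpha|\le\ell+4n}\|\delta_{k,\alpha}F\|_1 .
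\]
The same holds with $\widetilde Q_k,q_\alpha$ in place of $\widetilde P_k,p_\alpha$.
\end{lemma}
\pf Let $\partial_s\varphi_s=-\mathcal L_s\varphi_s$ with $\varphi_1=\varphi$, so that $|\varphi_s|\le1$. Differentiate
\[
s\mapsto\sum_{|\alpha|\le\ell}p_\alpha s^{|\alpha|/2}\,\E_\xi[F\,V_{k,\alpha}\varphi_s(X_{t_k})].
\]
By the recursion for $p_\alpha$, only words $\alpha ab$ with $|\alpha|\le\ell<|\alpha ab|$ remain, each with a coefficient of modulus at most $\frac12$. Apply \eqref{ibp} and integrate over $[0,1]$.

For the second claim put $Z=\sum_i\zeta^iV_{k,(i,0)}$. The derivative of $\sum_{l\le\ell}s^lZ^le^{(1-s)Z}\varphi/l!$ is $-s^\ell Z^{\ell+1}e^{(1-s)Z}\varphi/\ell!$. Apply \eqref{ibp}, integrate, and use $\E|\zeta^{i_1}\cdots\zeta^{i_{\ell+1}}|\le(\ell+1)!$. \qed

\smallskip
Define $c_\alpha$ recursively by
\begin{equation}\label{cq}
p_\alpha=\sum_{\alpha=\alpha'\alpha''}c_{\alpha'}q_{\alpha''}.
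\end{equation}
Then $c_\emptyset=1$, $c_\alpha=0$ for $0<|\alpha|<4$, and $|c_\alpha|\le2^{|\alpha|}$ by induction. A \emph{term of order $\ell$} is an expression
\[
c_{\alpha_1}\cdots c_{\alpha_b}\,\delta_{k_b,\alpha_b}\cdots\delta_{k_1,\alpha_1}1,\qquad k_1<\dots<k_b,\quad|\alpha_i|\ge4,\quad\sum|\alpha_i|=\ell .
\]
There are at most $(4m)^\ell(\nu M)^{\ell/4}$ of them. Let $\W_k^{(\ell)}$ be the sum of those with $k_b<k$, and put $\W_k^{(0)}=1$ and $\W_k=\sum_{\ell\le\nu}\W_k^{(\ell)}$. Divergences have mean zero, so $\E_\xi\W_k=1$. If $y$ is regular at all steps before $k$, then $\|\W_k^{(\ell)}\|_{2\nu}\le(8\vartheta)^\ell$.

The sum $\W_k$ is too long to evaluate, so we estimate it. With probability $2^{-\ell}$, for $4\le\ell\le\nu$, choose a term of $\W_k^{(\ell)}$ uniformly. Let $\tilde\delta_1,\dots,\tilde\delta_l$ be its operators $\delta_{k,a}$ in order of application, each multiplied by $(r\sqrt M)^{|a|}$. Draw independent uniform signs $\chi_i$ and form
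\begin{equation}\label{polar}
\chi_1\cdots\chi_l\,[\lambda^l]\;e^{\lambda\chi_l\tilde\delta_l}\cdots e^{\lambda\chi_1\tilde\delta_1}1,
\end{equation}
where $[\lambda^l]$ extracts a coefficient of a formal power series. The mean of \eqref{polar} over the signs is $\tilde\delta_l\cdots\tilde\delta_11$. Let $\widehat\W_k$ be $1$ plus \eqref{polar}, the latter multiplied by $c_{\alpha_1}\cdots c_{\alpha_b}(r\sqrt M)^{-\ell}$ and divided by the probability of the chosen term. If no term is chosen, let $\widehat\W_k=1$.

Thus $\widehat\W_k$ is an unbiased estimator of $\W_k$. If $y$ is regular before step $k$, Lemma~\ref{weights} bounds the $L^{2\nu}$ norm of \eqref{polar} by $\Theta^ll^l/l!\le(e\Theta)^l$. Hence
\begin{equation}\label{est}
\|\widehat\W_k-1\|_{2\nu}\le\max_{\ell\ge4}(16e\vartheta)^\ell\le\tfrac14 .
\end{equation}

\subsection{The method}

One \emph{run} of the method uses model (S) and proceeds as follows.
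\begin{enumerate}
\item Draw $y$ and $\nu$ independent directions. Let $\sigma$ be the first step at which one of the directions does not pass. Put $\sigma=\nu M$ if there is no such step.
\item Draw a new $\xi$ and the estimator $\widehat\W_\sigma$. Accept with probability $\widehat\W_\sigma/2$, clipped to $[0,1]$. Repeat this step, with the same $y$, until acceptance or until $\nu$ trials have been made.
\item Return $t_\sigma$ and $Y=X_{t_\sigma}(\omega(z_*))$ for the last $\xi$.
\end{enumerate}

\begin{proposition}\label{run}
A run costs $\poly(\nu)$ operations. For $\varphi\in C_b^\infty$ with $|\varphi|\le1$,
\[
\big|\E\,P_{1-t_\sigma}\varphi(Y)-\E\,P_1\varphi(x+2^{-n}\omega_0)\big|\le2^{-\nu/4}.
\]
\end{proposition}
\pf We begin with the cost. The polynomials $D_k$ and $N_{k,a}$ have arithmetic circuits of size $\poly(\nu)$, and the coefficients in \eqref{test} are found by interpolation in $z$. Differentiating the circuits gives circuits for $U_{k,a}$ and $\delta U_{k,a}$, dividing only by $D_k>0$. Terms are counted and drawn by recursion on the weight, and \eqref{cq} computes $c_\alpha$ from the prefixes of $\alpha$. For \eqref{polar}, use the identity of formal series
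\[
e^{\lambda\delta(\,\cdot\,U)}F(\xi)=F(\Xi_1)\exp\Big(\lambda\int_0^1(\delta U)(\Xi_s)\dd s\Big),\qquad\dot\Xi=-\lambda U(\Xi),\quad\Xi_0=\xi .
\]
Modulo $\lambda^{l+1}$, each of the $l$ flows is found by $l$ Picard iterations on polynomials in $(\lambda,s)$. All of this takes $\poly(\nu)$ operations.

Let $\sigma'$ be the minimum of $\sigma$ and the first step at which $y$ is not regular. Then $\PP(\sigma'\ne\sigma)\le\nu M2^{-\nu}$. Put $\psi_k=P_{1-t_k}\varphi$ and suppose that $k<\sigma'$. Take the test function $e^{h_kV_0}\psi_{k+1}$. Apply Lemma~\ref{expand}, with truncation at $\nu-\ell$, to $\W_k^{(\ell)}$ for $\widetilde P_k$ and to $\W_{k+1}^{(\ell)}$ for $\widetilde Q_k$. Sum over $\ell\le\nu$. Since
\[
\W_{k+1}^{(\ell)}=\sum_{|\alpha|\le\ell}c_\alpha\,\delta_{k,\alpha}\W_k^{(\ell-|\alpha|)},
\]
the main terms agree by \eqref{cq}. The remainders have total weight in $(\nu,2\nu]$. Lemma~\ref{weights} gives
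\[
\big|\E_\xi[\W_k\psi_k(X_{t_k})]-\E_\xi[\W_{k+1}Q_k\psi_{k+1}(X_{t_k})]\big|\le2\sum_{\ell>\nu}(\ell+1)(8\vartheta)^\ell\le2^{-\nu}.
\]
The increment $\zeta_k$ is standard normal and independent of $\{k<\sigma'\}$, $\W_{k+1}$ and $X_{t_k}$. Averaging over $y$ and telescoping, we obtain
\[
\big|\E[\W_{\sigma'}\psi_{\sigma'}(X_{t_{\sigma'}})]-\E\psi_0(X_0)\big|\le\nu M2^{-\nu}.
\]
On $\{\sigma'=\sigma\}$, \eqref{est} shows that clipping changes $\widehat\W_\sigma/2$ by at most $16^{-\nu}$ in mean. So a trial is accepted with probability $\frac12+O(16^{-\nu})$. The conditional law of the returned $\xi$ therefore differs by $O((2/3)^\nu)$ in total variation from the Gaussian measure weighted by $\W_\sigma$. On $\{\sigma'\ne\sigma\}$ use $\E_\xi|\W_{\sigma'}|\le2$. \qed

\smallskip
It remains to show that a run usually reaches $t_\sigma=1$.

\section{Regularity properties of the Malliavin matrix}

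\subsection{Continuity of the logarithm of the determinant}

Let $\mathcal G$ be the class of processes
\[
G_t=\log\det\Big(I+\int_0^t\beta_s\beta_s^*\,\dd s\Big),\qquad\beta_s=\sum_w\beta^wS_w(0,s),
\]
where the sum is finite and the $\beta^w$ are constant matrices. The degree and the dimensions are arbitrary. Each $G\in\mathcal G$ is increasing. The class is invariant under scaling of time. By Chen's identity, $G_{t+\cdot}-G_t$ belongs to $\mathcal G$ conditionally on $\mathcal F_t$. Put
\[
e_t(s)=\E[G_{t+s}-G_t\mid\mathcal F_t],\qquad H_t(\rho)^4=\int_1^\infty\frac{e_t(\lambda^2\rho^2)^4}{\lambda^4}\dd\lambda,\qquad\Phi_t(\rho)=\int e_t(\lambda^2)\,\pi_\rho(\dd\lambda).
\]
These are finite, because the moments of $G_s$ grow logarithmically. As $e_t$ is increasing,
\begin{equation}\label{basic}
e_t(\lambda^2\rho^2)\le C\max(1,|\lambda|)^{3/4}H_t(\rho),\qquad e_t(\rho^2)\le2\Phi_t(\rho)\le CH_t(\rho).
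\end{equation}
Evaluate $e^{G}$ at the end of the path $s\mapsto(\lambda^2s,\lambda W_s)$, $s\in[0,1]$. The result is a polynomial in $\lambda$, at least $1$ on $\R$, and for real $\lambda$ it has the law of $e^{G_{\lambda^2}}$. Applying (P3) conditionally on $\mathcal F_t$, we see that
\begin{equation}\label{convex}
\Phi_t(\rho)\text{ is increasing in $\rho$ and convex in }\log\rho .
\end{equation}

\begin{theorem}\label{key}
There are absolute constants $c,C>0$ such that, for all $G\in\mathcal G$ and $0<\rho\le1$,
\[
\int_{1/2}^1\E H_t(\rho)^4\,\dd t\le C\rho^{2+c}H_0(1)^4 .
\]
\end{theorem}

A grid of spacing $\rho^2$ has $\rho^{-2}$ points. It is the gain $\rho^c$ that allows a union bound over such a grid.

\smallskip
\pf Write $H=H_0(1)$.

\emph{Step 1: a reverse H\"older inequality.} Let $a_p(s)=\|G_s\|_p$ and $[a]=(\int_1^\infty a(\lambda^2)^4\lambda^{-4}\dd\lambda)^{1/4}$. Then $[a_1]=H$, and $[a(k\,\cdot)]\le k^{3/8}[a]$ for $k\ge1$.

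Let $W'$ be an independent Brownian motion. Let $G^{(z)}$ be the value of $G$ at the end of the path
\[
v\mapsto\big(s(1+z^2)v,\ \sqrt s\,(W_v+zW'_v)\big),\qquad v\in[0,1].
\]
Then $\exp G^{(z)}$ is a polynomial in $z$ that is at least $1$ on $\R$. By (P3), $G^{(0)}\le\int G^{(z)}\pi_\varrho(\dd z)$ for every $\varrho>0$. The expectation of $G^{(z)}$ over $W'$ is the Mehler operator, with correlation $(1+z^2)^{-1/2}$, applied to a copy of $G_{s(1+z^2)}$. This operator is a contraction on $L^4$. By Nelson's theorem \cite{Nu}, it is a contraction from $L^2$ to $L^4$ if $z^2\ge2$. Hence
\[
a_4(s)\le\int_{|z|<2}a_4(s(1+z^2))\,\pi_\varrho(\dd z)+\int_{|z|\ge2}a_2(s(1+z^2))\,\pi_\varrho(\dd z).
\]
By Minkowski's inequality, $[a_4]\le C\varrho^{-1}[a_4]+C_\varrho[a_2]$. By H\"older's inequality, $[a_2]\le[a_1]^{1/3}[a_4]^{2/3}$. Taking $\varrho$ large gives $[a_4]\le CH$.

For $t\le1$ we have $e_t(\lambda^2)\le\E[G_{1+\lambda^2}\mid\mathcal F_t]$. Doob's inequality now yields
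\begin{equation}\label{doob}
\|G_2\|_4+\|H_*\|_4\le CH,\qquad H_*=\sup_{t\le1}H_t(1).
\end{equation}

\emph{Step 2: a gain at small scales.} Let $0<v\le\frac12$, $k\ge2$ and $v'=v/k^2$. By \eqref{convex}, applied at $v'<v<1$,
\[
\Phi_t(v)\le\Phi_t(v')+\frac{2\log k}{\log(1/v)}\Phi_t(1).
\]
Split the integral $\Phi_t(v')$ at $|\lambda|=kv'$ and use \eqref{basic}. This gives $\Phi_t(v')\le e_t(v^2/k^2)+Ck^{-1}H_t(1)$. Therefore
\[
e_t(v^2)\le2e_t(v^2/k^2)+C\epsilon H_t(1),\qquad\epsilon=\frac1k+\frac{\log k}{\log(1/v)} .
\]
Since also $e_t(v^2)\le CH_t(1)$, we obtain
\[
e_t(v^2)^4\le CH_t(1)^3\big(e_t(v^2/k^2)+\epsilon\,e_t(v^2)\big).
\]
For $s\le1$, monotonicity gives $\int_0^1(G_{t+s}-G_t)\dd t\le sG_2$. So, by \eqref{doob},
\[
\int_0^1\E[H_t(1)^3e_t(s)]\,\dd t\le s\,\E[H_*^3G_2]\le CsH^4 .
\]
Choose $k=2+\log(1/v)$. We conclude that
\[
\int_0^1\E e_t(v^2)^4\dd t\le v^2\eta(v)H^4\qquad(0<v\le1)
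\]
for a bounded function $\eta$, independent of $G$, with $\eta(0+)=0$. For $v>\frac12$ this follows directly from \eqref{doob}.

Now $H_t(\rho)^4=\rho^3\int_\rho^1e_t(v^2)^4v^{-4}\dd v+\rho^3H_t(1)^4$. Hence $\int_0^1\E H_t(\rho)^4\dd t=o(\rho^2)H^4$, uniformly over $\mathcal G$. Fix $\rho_0\le\frac12$ such that
\begin{equation}\label{contr}
\int_0^1\E H_t(\rho_0)^4\dd t\le\tfrac12\rho_0^2H^4\qquad\text{for all }G\in\mathcal G .
\end{equation}

\emph{Step 3: iteration.} Let $U_0,U_1,\dots$ be uniform on $[0,1]$, independent of each other and of $W$. Put $T_l=\sum_{i<l}\rho_0^{2i}U_i$. Apply \eqref{contr} conditionally at time $T_l$, with time scaled by $\rho_0^{2l}$. By induction,
\[
\E H_{T_l}(\rho_0^l)^4\le(\rho_0^2/2)^lH^4 .
\]
For $l\ge1$, the density of $T_l$ equals $1$ on $[\frac12,1]$. Since $H_t(\rho)$ increases with $\rho$, the theorem follows. The case $\rho>\rho_0$ is covered by \eqref{doob}. \qed

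\subsection{Domination of all brackets}

We return to the triangular system. In either model, put
\[
\Lambda_t(\rho)=\sum_{w,i}\rho^{2\|w\|+2}\,|\Gamma_t^{-1/2}b_{w,i}(t)|^2 .
\]
In model (E), conditionally on $\omega_0$, the process $G_t=\log\det(4^n\Gamma_t)$ belongs to $\mathcal G$.

\begin{lemma}\label{HL}
In model (E) there is $c_n\ge1/\poly(n)$ such that $H_t(\rho)\le1$ implies $\Lambda_t(c_n\rho)\le\frac19$.
\end{lemma}
\pf We first show that a homogeneous sum $\beta=\sum_{\|w\|=\ell}\beta^wS_w$, $\ell\ge1$, satisfies
\begin{equation}\label{lower}
|\beta^w|\le(Cm\ell^3)^\ell\|\beta_1\|_2 .
\end{equation}
Put $\partial_a\beta=\sum_w\beta^{wa}S_w$, so that $\dd\beta=\sum_a\partial_a\beta\circ\dd W^a$. By scaling, $\|\beta_s\|_2=s^{\ell/2}\|\beta_1\|_2$.

The function $s\mapsto\E|\beta_{1+s}-\beta_1|^2$ is a polynomial of degree at most $\ell$. On $[0,1/\ell]$ it is bounded by $4e\|\beta_1\|_2^2$, and its derivative at $0$ is $\sum_{i\ge1}\|\partial_i\beta_1\|_2^2$. So (P1) gives $\|\partial_i\beta_1\|_2\le C\ell^{3/2}\|\beta_1\|_2$. Similarly, $s\mapsto\E[\beta_{1+s}\mid\mathcal F_1]$ is an $L^2$-valued polynomial whose derivative at $0$ is $(\partial_0+\frac12\sum_i\partial_i^2)\beta_1$. Hence $\|\partial_0\beta_1\|_2\le Cm\ell^3\|\beta_1\|_2$. Iterating these bounds proves \eqref{lower}.

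Now condition on $\mathcal F_t$. By \eqref{jets}, $G_{t+\cdot}-G_t$ is generated by $\beta=\sum_\ell\beta^{(\ell)}$, where $\beta^{(\ell)}$ is homogeneous of order $\ell\le2n$ and has the coefficients $(\Gamma_t^{-1/2}b_{w,i}(t))_i$. Let $u$ be the Poisson extension of the log-polynomial in $\lambda$ used for \eqref{convex}. Then $\E u(i\rho)=\Phi_t(\rho)\le C$, so $u(i\rho)\le2C$ with probability at least $\frac12$.

On this event, (P3) and Harnack's inequality give $u(\lambda)\le u(\lambda+i\rho)\le C'$ for real $|\lambda|\le\rho$. Since $\operatorname{tr}A\le\det(I+A)$ for $A\ge0$,
\[
\Big\|\sum_\ell\lambda^{\ell+1}\beta^{(\ell)}\Big\|_{L^2[0,1]}\le C''\qquad(|\lambda|\le\rho).
\]
By (P1), $\|\beta^{(\ell)}\|_{L^2[0,1]}\le(\poly(n)/\rho)^{\ell+1}$ on the same event. By (P2) and scaling, a bound of this form holds for $\|\beta^{(\ell)}_1\|_2$. By \eqref{lower} it holds for each coefficient, the case $\ell=0$ being immediate. There are at most $(m+1)^\ell$ multi-indices of order $\ell$, and summation finishes the proof. \qed

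\begin{lemma}\label{prop}
In either model let $0\le t-s\le c\rho^2/\nu^4$, with $s,t$ mesh points in (S). Let $\mathsf L$ be an $\mathcal F_s$-measurable linear map from $\R^d$ to a Hilbert space, and put $v_t=(\rho^{\|w\|+1}\mathsf Lb_{w,i}(t))_{w,i}$. Then $\PP(|v_t|>3|v_s|)\le2^{-\nu}$.
\end{lemma}
\pf By \eqref{jets}, $\dd v=\rho^{-2}\mathsf T_0v\,\dd t+\rho^{-1}\sum_i\mathsf T_iv\circ\dd W^i$, where the shifts $(\mathsf T_av)_{w,i}=v_{aw,i}$ have operator norm at most $1$. Apply It\^o's formula in (E), and a second order Taylor expansion in each step of (S). In both cases
\[
\E[|v_t|^\nu\mid\mathcal F_s]\le\exp\big(C\nu^2m^2(t-s)/\rho^2\big)|v_s|^\nu\le e|v_s|^\nu .
\]
Markov's inequality gives the claim. \qed

\smallskip
For $\theta>0$ and $t$ in a block of length $\tau$, put $\rho(t)=\theta\sqrt\tau$. Let $\mathcal S$ be the set of the $\nu J$ left endpoints of windows. We take $J$ to be the least power of two above $C\nu^4/\theta^2$. Then Lemma~\ref{prop} applies within each window, with the radius $\rho(t)$ or a larger one.

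\begin{lemma}\label{good}
For each fixed $A\ge1$ there is $\theta\ge1/\poly(\nu)$ such that, in model (E),
\[
\sum_{s\in\mathcal S}\PP\big(\Lambda_s(\rho(s))>1\big)\le\nu^{-A}.
\]
\end{lemma}
\pf Let $p(t)=\PP(\Lambda_t(2\rho(t))>\frac19)$. On the first block, $\E\Lambda_t(2\rho(t))\le2^{\poly(n)-\nu}$, so $p(t)\le2^{-\nu/2}$. This also handles $s=0$.

Every other block has the form $[\tau,2\tau)$. Jensen's inequality gives $\E[G_t\mid\omega_0]\le\poly(n)\log(2+t+|\omega_0|)$. Hence the process $t\mapsto G_{2\tau t}$ has $\E H_0(1)^4\le\poly(n)$. For $\theta\le c_n/2$, Theorem~\ref{key} and Lemma~\ref{HL} give
\[
\frac1\tau\int_\tau^{2\tau}p(t)\,\dd t\le\poly(n)\,\theta^{2+c}.
\]
Let $s\in\mathcal S\setminus\{0\}$, and let $t$ lie in the window ending at $s$. Then $\Gamma_s\ge\Gamma_t$ and $\rho(s)\le2\rho(t)$. Lemma~\ref{prop} with $\mathsf L=\Gamma_t^{-1/2}$ gives $\PP(\Lambda_s(\rho(s))>1)\le p(t)+2^{-\nu}$. Average over $t$ in this window and sum over $s$. The total is at most
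\[
\nu J\big(\poly(n)\theta^{2+c}+2^{1-\nu/2}\big).
\]
Since $J\le C\nu^4/\theta^2$, we may take for $\theta$ a sufficiently negative power of $\nu$. \qed

\begin{lemma}\label{pass}
Let $\theta,\eta\ge1/\poly(\nu)$. There is $r\ge1/\poly(\nu)$, independent of $M$, with the following property in either model. Suppose that with probability at least $1-\eta$ we have $\Lambda_s(\rho(s))\le8$ for all $s\in\mathcal S$. Then, with probability at least $1-2\eta$ over $y$ and $\nu$ independent directions, all the directions pass at all steps.
\end{lemma}
\pf For $s\in\mathcal S$ and a mesh point $t$ with $\lfloor t\rfloor=s$, put
\[
F_{s,t}=\big(\rho(s)^{\|w\|+1}A_s^*\adj(\Gamma_s)b_{w,i}(t)\big)_{w,i}.
\]
We may assume that these polynomials have degree at most $B$. Note that $|F_{s,s}|^2=(\det\Gamma_s)^2\Lambda_s(\rho(s))$.

Apply Lemma~\ref{kane} to $\det\Gamma_s$ and $F_{s,s}$, for each $s\in\mathcal S$ and each direction. The number of applications does not depend on $M$. So there is $r_1\ge1/\poly(\nu)$, independent of $M$ and at most $1/B$, such that with probability at least $1-\frac32\eta$,
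\[
\det\Gamma_s(\omega(z))\le2\det\Gamma_s(y),\qquad|F_{s,s}(\omega(z))|\le6\det\Gamma_s(y)\qquad(|z|\le r_1).
\]
Each $\omega(z)$ is standard Gaussian. Apply Lemma~\ref{prop} at $16B^2+1$ equally spaced points $z\in[-r_1,r_1]$, for all $t$ and all directions. Outside a further event of probability $\poly(\nu)2^{-\nu}$, we get $|F_{s,t}(\omega(z))|\le18\det\Gamma_s(y)$ at these points.

We have $h_k/\rho(t_k)^2=1/(\theta^2M)$. So $N_{k,(i,j)}$ is $(\theta\sqrt M)^{-2j-1}/j!$ times the component of $F_{s,t_k}$ with index $(0\cdots0,i)$, with $j$ zeros. Now (P1), applied to \eqref{coef}, gives \eqref{test} for $r=c\min(\theta,r_1/B^2)$.

Finally, $\E\det\Gamma_s\le(2\nu M)^{\poly(n)}\le2^{\nu/2}$. Hence the condition $D_k(y)\le2^\nu$ fails for some $k$ with probability at most $\nu J2^{-\nu/2}$. \qed

\section{Exponential convergence rates}

\subsection{Convergence rate for triangular systems}

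Theorem~\ref{key} uses the exact scaling of Brownian motion, whereas the method runs in model (S). The following coarse estimate lets us pass from one model to the other.

\begin{proposition}\label{tv}
For each fixed $A\ge1$ there is $C$ such that, if $M\ge\nu^C$, the laws of $X_{t_l}$ in (E) and (S) are within $\nu^{-A}$ in total variation, for every $l$.
\end{proposition}
\pf Work in (E). Choose $\theta,J,r$ by Lemmas~\ref{good} and~\ref{pass}, with exponent $A+1$. Let $\sigma$ be the minimum of $l$ and the first step at which $y$ is not regular. At such a step, $\nu$ directions all pass with probability at most $2^{-\nu}$. Hence $\PP(\sigma<l)\le3\nu^{-A-1}$.

For $\varphi\in C_b^\infty$ with $|\varphi|\le1$, put $\psi_k=Q_k\cdots Q_{l-1}\varphi$. By the Markov property,
\[
\E\psi_\sigma(X_{t_\sigma})-\E\psi_0(X_0)=\sum_{k<l}\E\big[\mathbf 1_{k<\sigma}(P_{h_k}-Q_k)\psi_{k+1}(X_{t_k})\big].
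\]
Condition on $y$ and apply Lemma~\ref{expand} with $F=1$ and $\ell=3$. The main terms cancel. By Lemma~\ref{weights}, each summand is bounded by $C(m\kappa)^4$. The sum is therefore at most $C\nu(m\Theta/r)^4/M$.

Moreover, $\E\psi_\sigma(X_{t_\sigma})$ differs from $\E\varphi(X_{t_l})$ by at most $2\PP(\sigma<l)$, and $\E\psi_0(X_0)$ is the expectation of $\varphi$ in (S). \qed

\begin{proposition}\label{finish}
There are $\nu,J,M,1/r\le\poly(n)$, depending only on $n$, for which a run returns $t_\sigma=1$ with probability at least $\frac34$.
\end{proposition}
\pf We enlarge the state to $(X,K,Z^1,\dots,Z^{n^2})$, where
\[
\dd K=-\sum_{i=0}^mKV_i'(X)\circ\dd W^i,\qquad\dd Z^l=\sum_{i=1}^mKV_i(X)\circ\dd W^{l,i}.
\]
The $W^{l,i}$ are new independent Brownian motions, $K_0=I$ and $Z_0^l=0$. Give $K_{ab}$ the degree $n+1-\gamma_b$, and each coordinate of $Z^l$ the degree $n+1$. Conditionally on $\omega_0$ with $|\omega_0|\le2^n$, this is a triangular system of size $\poly(n)$. Regard it as having size $n'=n^{C_1}$ with $C_1$ large, and put $\nu=(n')^{C_0}$. Choose $\theta,J$ for the original system by Lemma~\ref{good} with $A=1$.

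In both (E) and (S), conditionally on the original noise, the vectors $Z^l_s$ are independent centred Gaussian with covariance $\Gamma_s-4^{-n}I$. Put
\[
\widetilde\Gamma_s=4^{-n}I+n^{-2}\sum_lZ_s^l(Z_s^l)^* .
\]
Since $d\le n$, the standard bound for Gaussian sample covariances gives $\frac12\Gamma_s\le\widetilde\Gamma_s\le2\Gamma_s$ outside an event of probability $2e^{-cn^2}$.

Define $\widetilde\Lambda_s$ as $\Lambda_s(\rho(s))$ with $\widetilde\Gamma_s$ in place of $\Gamma_s$. It is a function of the enlarged state at time $s$. Let $\widetilde\Lambda'_s$ be its value when the enlarged initial state receives the Gaussian perturbation of size $2^{-n'}$ required in Proposition~\ref{tv}. We have $\widetilde\Gamma_s\ge4^{-n}I$, and the flows are polynomial. So, with probability at least $1-2^{-n}$, the dependence on the perturbation is Lipschitz with constant $2^{\poly(n)}$, where the exponent does not depend on $C_1$. For $C_1$ large, $|\widetilde\Lambda_s-\widetilde\Lambda_s'|\le1$ with probability at least $1-2^{1-n}$, in both models.

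Take $M$ so large that Proposition~\ref{tv} for the enlarged system has error at most $1/(100\nu J)$. Up to errors that are exponentially small in $n$,
\begin{align*}
\PP_{\rm S}(\Lambda_s(\rho(s))>8)&\le\PP_{\rm S}(\widetilde\Lambda'_s>3)\le\PP_{\rm E}(\widetilde\Lambda'_s>3)+\frac1{100\nu J}\\
&\le\PP_{\rm E}(\Lambda_s(\rho(s))>1)+\frac1{100\nu J}.
\end{align*}
The sum over $s\in\mathcal S$ is at most $\frac18$. Lemma~\ref{pass} with $\eta=\frac18$ now gives $r$, independently of $M$. Take $M$ large enough for \eqref{small} as well. \qed

\begin{theorem}\label{tri}
For a triangular system of size $n_0$ started at $x$, one can sample with $\poly(n_0)$ operations a random variable whose law is within $2^{-n_0}$ in $d_{\rm BL}$ of the law of $X_1$.
\end{theorem}
\pf Assume $n_0$ is large, and regard the system as having size $n=n_0^{C}$. Perform a run. If it returns $(t,Y)$ with $t<1$, perform a new run from $Y$, with $V_0$ multiplied by $1-t$ and the other fields by $\sqrt{1-t}$. Continue for at most $2n_0$ runs, and abort if the state exceeds $2^n$ in norm. By Proposition~\ref{finish}, the probability that $2n_0$ runs all stop early is at most $4^{-2n_0}$.

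We bound the intermediate states. Along a polygonal driving path, the function $\max(1,\max_a|x^a|^{1/\gamma_a})$ changes by at most $2^{n_0}$ times the $\ell^1$-length of the path. Every proposal $\omega$ is standard Gaussian. So, outside an event of probability $2^{-n}$, all the paths have length $\poly(n)$ and all the $\omega_0$ have norm $\poly(n)$. All states are then bounded by $2^{3n_0^2}$, and there is no abort.

Let $\varphi\in C_b^\infty$ be $1$-Lipschitz and bounded by $1$. On the ball of radius $2^{4n_0^2}$, the functions $P_t\varphi$, $t\le1$, are Lipschitz with constant $2^{\poly(n_0)}$. Consider the expectation of $P_s\varphi$ at the current state, where $s$ is the remaining time. By Proposition~\ref{run}, each run changes it by at most $2^{\poly(n_0)-n}$, including the effect of the perturbation $2^{-n}\omega_0$. For $C$ large the total error is below $2^{-n_0}$. \qed

\subsection{Convergence rate for general SDEs}

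\begin{theorem}\label{main}
There are an absolute constant $C$ and an algorithm with the following property. Let Assumption~\ref{ass} hold, and let $T\ge1$, $0<\varepsilon<\frac12$ and $0<\tau_1<\dots<\tau_{k_0}\le T$. The algorithm always stops after at most
\[
\big(d+m+s_0+k_0+L+T+\log(1/\varepsilon)\big)^C
\]
operations. It returns $Y_1,\dots,Y_{k_0}\in\mathbb B_{R+1}$, which can be coupled with the solution of \eqref{sde} so that
\[
\PP\Big(\max_{i\le k_0}|X_{\tau_i}-Y_i|>\varepsilon\Big)\le\varepsilon+\PP\Big(\sup_{t\le T}|X_t|>R\Big).
\]
\end{theorem}
\pf Compose $f$ and $g$ with the projection onto $\mathbb B_{R+2}$. By Cauchy's estimate, the new coefficients are $L$-Lipschitz. Let $\bar X$ solve the new equation. It agrees with $X$ until $X$ leaves $\mathbb B_R$. Put
\[
N=\lceil C(L^2T+d+\log(k_0/\varepsilon))\rceil .
\]
Refine the times $\tau_i$ to a grid with $k'\le k_0+\poly(N)$ steps, each of length $h\le c/(L^2N^4)$.

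\emph{One step.} Let $x\in\mathbb B_{R+1}$ and $x_1,\dots,x_N\in\R^d$. Let $f_j,g_j$ be the coefficients of $\lambda^{j-1}$ in the values of $f,g$ at $x+\sum_{i\le N}\lambda^ix_i$. Consider the It\^o system
\begin{equation}\label{taylor}
\dd x_j=hf_j\,\dd t+\sqrt h\,g_j\,\dd W,\qquad x_j(0)=0,\qquad1\le j\le N,\quad t\in[0,1].
\end{equation}
If $x_i$ has degree $i$, then $f_j$ and $g_j$ are homogeneous of degree $j-1$. So the Stratonovich form of \eqref{taylor} is triangular. Cauchy's estimates bound its coefficients by $2^{\poly(N+m)}$. Running the program for $f,g$ on truncated power series gives a circuit of polynomial size. Hence the system has size $\poly(N+m+s_0)$.

Let $\tau$ be the first time at which $|x_j|\ge2^{-j}/N$ for some $j$. Before $\tau$, we have $|\sum\lambda^ix_i|\le1$ for complex $|\lambda|\le2$. Thus $|f_j|,\|g_j\|\le2^{1-j}L$ for all $j\ge1$. The exponential martingale inequality gives
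\[
\PP(\tau\le1)\le2dN\exp\big(-c'/(hL^2N^2d)\big)\le2^{-N}.
\]
Before $\tau$, the process $Z=x+\sum_{j\le N}x_j$ stays in $\mathbb B_{R+2}$. Its drift and diffusion differ from $hf(Z)$ and $\sqrt h\,g(Z)$ by at most $2^{1-N}L\sqrt h$. Since $hL^2\le1$, Gronwall's inequality shows that the law of $Z_1$ is within $C2^{-N}$ in $d_{\rm BL}$ of the transition law of $\bar X$ from $x$ over time $h$. By Theorem~\ref{tri}, we can sample this transition law with error $CN2^{-N}$ at polynomial cost.

\emph{All steps.} Run the resulting chain along the grid. If it leaves $\mathbb B_{R+1}$, the algorithm returns zeros. For the analysis only, continue the chain outside this ball with the exact transitions of $\bar X$.

Two solutions of the Lipschitz equation, driven by the same noise, satisfy
\[
\E\sup_{t\le T}|\bar X_t^x-\bar X_t^{x'}|\le Ce^{CL^2T}|x-x'|.
\]
Replace the transitions of the chain by exact ones, one at a time, starting from the last. In the maximum metric on $(\R^d)^{k'}$, the laws of the chain and of $\bar X$ on the grid are then at $d_{\rm BL}$ distance at most
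\[
Ck'Ne^{CL^2T}2^{-N}<\varepsilon^2 .
\]
So they can be coupled to be within $\varepsilon$ of each other with probability at least $1-\varepsilon$. If they are, and $\sup_{t\le T}|X_t|\le R$, then $X=\bar X$ and the chain stays in $\mathbb B_{R+1}$. \qed

\smallskip
The factor $e^{CL^2T}$ appears in the proof but affects only the number of digits required. The radius $R$ affects the cost only through $L$.

\begin{corollary}\label{cor}
Let $f,g$ be polynomials, let $\mathcal A$ be the generator of \eqref{sde}, and fix $x_0$, $T$ and $p\ge1$.
\begin{enumerate}
\item[(i)] Suppose that some $U_0\in C^2(\R^d,[0,\infty))$ and constants $c>0$, $\alpha\ge0$ satisfy
\begin{equation}\label{lyap}
|x|^{1/c}\le c(1+U_0(x)),\qquad\mathcal AU_0+\tfrac12|g^*\nabla U_0|^2\le c+\alpha U_0 .
\end{equation}
Then $X_T$ can be sampled with $p$-Wasserstein error $\varepsilon$ at cost $O((\log(1/\varepsilon))^{C'})$, for some $C'$ depending on the equation.
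\item[(ii)] If $\sup_{t\le T}|X_t|$ merely has all moments, the same accuracy costs $O(\varepsilon^{-\eta})$ for every $\eta>0$.
\end{enumerate}
\end{corollary}
\pf Under \eqref{lyap}, It\^o's formula shows that $\exp(e^{-\alpha t}U_0(X_t)-ct)$ is a local supermartingale. Hence
\begin{equation}\label{tail}
\PP\Big(\sup_{t\le T}U_0(X_t)>e^{\alpha T}\big(U_0(x_0)+cT+\log(1/\varepsilon)\big)\Big)\le\varepsilon .
\end{equation}
So $\PP(\sup_{t\le T}|X_t|>R)\le\varepsilon$ for some $R$ polynomial in $\log(1/\varepsilon)$. In case (ii) this holds with $R=C_q\varepsilon^{-1/q}$, for any $q$. In both cases $L$ is polynomial in $R$. The coupling in Theorem~\ref{main} gives
\[
\|X_T-Y\|_p\le\varepsilon+(\|X_T\|_{2p}+R+1)(2\varepsilon)^{1/(2p)}.
\]
Now replace $\varepsilon$ by a constant multiple of $\varepsilon^{4p}$, and take $q$ large in case (ii). \qed

\section{Examples}

\noindent\textbf{Models with exponential integrability.} Condition \eqref{lyap} follows from conditions (2) and (3) of the Milstein convergence theorem in \cite{DW}. Neither their local monotonicity condition nor their Lipschitz condition on $g$ is needed. Corollary~\ref{cor}(i) thus applies to the Lorenz equation with additive noise and to the experimental psychology model of \cite[Section 6]{DW}. It also applies to the van der Pol, Duffing--van der Pol, Brownian and Langevin models listed there, when their data are polynomial.

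\medskip\noindent\textbf{Fluid models with arbitrary forcing.} Consider
\[
\dd X=(\mathcal B(X,X)-\mathsf AX+F)\,\dd t+\Sigma\,\dd W,
\]
where $\mathcal B$ is bilinear, $\langle\mathcal B(x,x),x\rangle=0$, and $\langle\mathsf Ax,x\rangle\ge a|x|^2$ with $a>0$. This covers the Lorenz-96 system, shell models, and Galerkin truncations of the Navier--Stokes equations in two or three dimensions. The matrix $\Sigma$ may have any rank.

Take $U_0=\gamma|x|^2$ with $\gamma=a/(2+2\|\Sigma\|^2)$. The second inequality in \eqref{lyap} holds with $\alpha=0$ and $c=\gamma(\|\Sigma\|^2+|F|^2/a)$. By \eqref{tail}, we may take
\[
R^2=1+|x_0|^2+(\|\Sigma\|^2+|F|^2/a)\,T+\gamma^{-1}\log(1/\varepsilon).
\]
The cost is therefore polynomial in $d$, $m$, $T$, $1/a$, the norms of the data and $\log(1/\varepsilon)$, whether or not the dynamics is chaotic.

\medskip\noindent\textbf{Lorenz equation with multiplicative noise.} Let $f,g$ be polynomials with $\langle x,f(x)\rangle\le C(1+|x|^2)$ and $\|g(x)\|\le C(1+|x|)$. The Lorenz equation with linear multiplicative noise is an example, and here exponential moments are not assumed. The process $\log(1+|X_t|^2)$ has a drift bounded above and a bounded diffusion coefficient. So we may take $R=\exp(C\sqrt{\log(1/\varepsilon)})$, and the cost is at most $\exp(C'\sqrt{\log(1/\varepsilon)})$.

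\medskip
These are complexity bounds in the real number model. We have not analysed rounding errors. The exponent $C$ given by the proof is large, we have not tried to reduce it, and we report no numerical experiments.

\begin{thebibliography}{99}\small
\bibitem{BT} V. Bally and D. Talay. The law of the Euler scheme for stochastic differential equations I. \emph{Probab. Theory Related Fields} 104, 1996.
\bibitem{BA} G. Ben Arous. Flots et s\'eries de Taylor stochastiques. \emph{Probab. Theory Related Fields} 81, 1989.
\bibitem{BR} A. Beskos and G. O. Roberts. Exact simulation of diffusions. \emph{Ann. Appl. Probab.} 15, 2005.
\bibitem{BJL} J. Blanchet, J. Jin and H. Liu. Exact simulation of multivariate diffusions and bridges. arXiv:2610.11330.
\bibitem{BZ} J. Blanchet and F. Zhang. Exact simulation for multivariate It\^o diffusions. \emph{Adv. Appl. Probab.} 52, 2020.
\bibitem{CW} A. Carbery and J. Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$. \emph{Math. Res. Lett.} 8, 2001.
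\bibitem{CCRZ} F. Chen, S. Chewi, A. Rakhlin and M. S. Zhang. Exact simulation of diffusions and improved algorithms for log-concave sampling. arXiv:2608.05022.
\bibitem{CC} J. M. C. Clark and R. J. Cameron. The maximum rate of convergence of discrete approximations for stochastic differential equations. In \emph{Stochastic Differential Systems}, Springer, 1980.
\bibitem{DW} L. Dai and X. Wang. Higher order numerical methods for SDEs without globally monotone coefficients. arXiv:2410.04697.
\bibitem{Da} A. M. Davie. KMT theory applied to approximations of SDE. In \emph{Stochastic Analysis and Applications 2014}, Springer, 2014.
\bibitem{FL} G. Flint and T. Lyons. Pathwise approximation of SDEs by coupling piecewise abelian rough paths. arXiv:1505.01298.
\bibitem{Ge} F. W. Gehring. The $L^p$-integrability of the partial derivatives of a quasiconformal mapping. \emph{Acta Math.} 130, 1973.
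\bibitem{HJ20} M. Hutzenthaler and A. Jentzen. On a perturbation theory and on strong convergence rates for stochastic ordinary and partial differential equations with nonglobally monotone coefficients. \emph{Ann. Probab.} 48, 2020.
\bibitem{HJK11} M. Hutzenthaler, A. Jentzen and P. E. Kloeden. Strong and weak divergence in finite time of Euler's method for stochastic differential equations with non-globally Lipschitz continuous coefficients. \emph{Proc. R. Soc. A} 467, 2011.
\bibitem{HJK12} M. Hutzenthaler, A. Jentzen and P. E. Kloeden. Strong convergence of an explicit numerical method for SDEs with nonglobally Lipschitz continuous coefficients. \emph{Ann. Appl. Probab.} 22, 2012.
\bibitem{HJW} M. Hutzenthaler, A. Jentzen and X. Wang. Exponential integrability properties of numerical approximation processes for nonlinear stochastic differential equations. \emph{Math. Comp.} 87, 2018.
\bibitem{JMY} A. Jentzen, T. M\"uller-Gronbach and L. Yaroslavtseva. On stochastic differential equations with arbitrary slow convergence rates for strong approximation. \emph{Commun. Math. Sci.} 14, 2016.
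\bibitem{Ka} D. M. Kane. The correct exponent for the Gotsman--Linial conjecture. arXiv:1210.1283.
\bibitem{LV} T. Lyons and N. Victoir. Cubature on Wiener space. \emph{Proc. R. Soc. A} 460, 2004.
\bibitem{MY} T. M\"uller-Gronbach and L. Yaroslavtseva. On hard quadrature problems for marginal distributions of SDEs with bounded smooth coefficients. arXiv:1603.08686.
\bibitem{Nu} D. Nualart. \emph{The Malliavin Calculus and Related Topics}, 2nd ed. Springer, 2006.
\bibitem{PG} A. Pouly and D. S. Gra\c ca. Computational complexity of solving polynomial differential equations over unbounded domains. arXiv:1409.0451.
\end{thebibliography}
\end{document}
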